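\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{definition}{Definition}
\newtheorem{invariant}{Invariant}

\newcommand{\eps}{\epsilon}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Omt}{\widetilde{\Omega}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\loss}{\mathrm{loss}}
\newcommand{\dem}{\mathrm{dem}}
\newcommand{\Settle}{\textnormal{\textsf{Settle}}}
\newcommand{\sm}{\setminus}

\title{Deterministic Fully Dynamic Maximal Matching\\ with $O(n^\eps)$ Worst-Case Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
After an edge update, a maximal matching of an $n$-vertex graph can be repaired in $O(n)$ time by scanning two neighborhoods. How much faster can a deterministic algorithm be if it has to be fast on every single update?

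\smallskip

We show that $O(n^\eps)$ \emph{worst-case} update time is possible for every constant $\eps>0$. The best previous deterministic bounds were $O(\sqrt m)$ in the worst case, where $m$ is the number of edges (Neiman and Solomon, STOC'13), and $n^{1/2+o(1)}$ amortized (Chuzhoy, Khanna, and Song, STOC'26). The matching is read through $O(\log n)$-time lookups, and $O(n^\eps)$ of its edges change per update on average.

\smallskip

This separates maximal matching from maximal independent set, for which deterministic combinatorial algorithms need $n^{1-o(1)}$ update time under a standard hypothesis.
\end{abstract}

\section{Introduction}

A dynamic graph algorithm keeps a solution up to date while edges are inserted and deleted. For symmetry-breaking problems such as maximal independent set (MIS) and maximal matching, solutions can be repaired locally. The difficulty is to find the repair without reading whole neighborhoods. When the updates are fixed in advance, randomization gives both problems polylogarithmic or constant update time~\cite{BGS11,Sol16,BFH19,BDH19,CZ19}. These algorithms hide their choices from the adversary, which a deterministic algorithm cannot do.

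Assadi, Onak, Schieber, and Solomon~\cite{AOSS18} gave the first deterministic MIS algorithm with update time sublinear in the number of edges $m$. Their amortized bound of $O(m^{3/4})$ was improved to $O(m^{2/3})$~\cite{GK21,DZ18}; see~\cite{CFZ26} for recent progress against adaptive adversaries. They compared MIS with maximal matching, which is MIS on line graphs, and noted that even there determinism seemed to cost a polynomial factor. For MIS we now have evidence that this cost is real. Under the combinatorial Boolean matrix multiplication hypothesis, every deterministic combinatorial algorithm needs $n^{1-o(1)}$ amortized update time~\cite{BBFKS26}.

For maximal matching the question has been open since the work of Ivkovi\'c and Lloyd~\cite{IL93}. Neiman and Solomon~\cite{NS13} obtained $O(\sqrt m)$ worst-case time, which is linear in $n$ on dense graphs. Bernstein, Bhattacharya, Kiss, and Saranurak~\cite{BBKS25} broke this barrier with $\Ot(n^{8/9})$ amortized time, and Chuzhoy, Khanna, and Song~\cite{CKS26} reached $n^{1/2+o(1)}$ amortized time. In this paper we make the exponent arbitrarily small and remove the amortization.

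\subsection{Problem Statement and Our Results}

A matching is \emph{maximal} if every edge of the graph has a matched endpoint. In the fully dynamic problem, the vertex set is fixed and each update inserts or deletes one edge.

\begin{theorem}\label{thm:main}
For every constant $\eps>0$, a maximal matching of an initially empty graph on $n$ vertices can be maintained deterministically with $O(n^\eps)$ worst-case time per edge insertion or deletion. Between updates, the mate of any vertex can be looked up in $O(\log n)$ time, and the matching can be listed in $O(\log n)$ time per edge.
\end{theorem}

\paragraph{Deterministic and Worst-Case.} The bound holds for every update, even when the adversary sees the whole memory of the algorithm. The algorithm is combinatorial, so together with~\cite{BBFKS26} it shows that maximal matching is indeed easier than MIS, as~\cite{AOSS18} expected. It gives nothing new for MIS in general graphs, and its hidden constants grow very quickly with $1/\eps$.

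\paragraph{Adjustment Complexity.} As in the randomized worst-case algorithm of~\cite{BFH19}, an update may redirect a pointer to a matching that was prepared in the background. So one update may change many matched edges. The changes number $O(n^\eps)$ per update on average and can be listed in that amortized time. We do not obtain a worst-case bound on their number, and leave this open.

\subsection{Overview of Our Techniques}

\paragraph{Blocks.} A vertex that is always matched never needs to be scanned. This observation goes back to~\cite{NS13} and underlies~\cite{BBKS25,CKS26}. We use it in an exact form. Any graph of average degree $D$ contains nearly regular bipartite expanders, which we call \emph{blocks}. We keep a \emph{perfect} matching in each block, and a block gives up only about one vertex per $D$ deletions. Removing blocks thins out the graph by a factor $K=n^\eps$, and we recurse on the rest.

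\paragraph{Hungry Vertices and Slots.} A vertex of high degree need not lie in a dense subgraph. We pass only a few of its edges down the recursion and declare it \emph{hungry}: the lower levels must match it. The trouble is that its neighbors may later enter blocks. Each block therefore sends a few of its vertices, called \emph{slots}, down the recursion, and edges from the block to hungry vertices are redirected to the slots. If a redirected edge is used, the block gives up its true endpoint and takes back the slot. For this to work, the vertices given up must be sparse in every neighborhood of the block. We ensure this by drawing them from a few colors of a Reed--Solomon code. If the slots become overloaded, we have found a dense subgraph and form new blocks.

\paragraph{Worst-Case Bounds.} By a known reduction~\cite{NS17,JS21}, it suffices to handle a constant number of batches, each in time nearly proportional to \emph{its own} size. So no batch may draw on potential stored by earlier ones. We give every batch fresh slack in all thresholds, route its flows in the residual network of the earlier batches, and rank the blocks so that damage propagates only downwards.

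\paragraph{Borrowed Tools.} Our balancing lemma is a variant of local push--relabel~\cite{SW19}, with lazily updated levels as in~\cite{BHI15}. Pruning follows~\cite{NSW17,SW19}, except that we need a stronger guarantee. The path oracle adapts the recursion of~\cite{CS21,BPS20}. Alternating regularization with expander extraction is a known device in extremal graph theory~\cite{JLMY21,CJMM24}, and~\cite{DKW15} used the cut-matching framework to find sparse regular expanding subgraphs.

\paragraph{Organization.} Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:warm} solves the base case of the recursion as a warm-up. Section~\ref{sec:main} proves Theorem~\ref{thm:main} using blocks, and Section~\ref{sec:blocks} constructs them.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.} Fix $\eps\le 1/20$ and let $n$ be large in terms of $\eps$. We prove a bound of $n^{O(\eps)}$ with an absolute constant in the exponent, and rescale $\eps$ at the end. Other hidden constants, and the powers of $\log n$ in $\Ot$ and $\Omt$, may depend on $\eps$. Let $r=\lceil 1/\eps\rceil+2$. We write $\poly(\cdot)$ for a polynomial whose degree depends only on $r$.

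Section~\ref{sec:blocks} works with a prime $q=\Theta(n^\delta)$ and has overhead $\Gamma=\poly(q)\ge q^3$. We choose the constant $\delta>0$ so that $\Gamma\le n^{\eps^7}$. Let $\zeta=2^{-\sqrt{\log n}}$. It is smaller than any inverse polylogarithm and larger than any inverse power of $q$. We ignore the rounding of large parameters and compute with reals to $O(\log n)$ bits.

We write $e(S,T)$ for the number of edges or arcs from $S$ to $T$. A graph has \emph{expansion} $h$ if $e(Q,\overline Q)\ge h\min(|Q|,|\overline Q|)$ for all $Q$. We use three known deterministic algorithms.

\begin{fact}[\cite{Rag88}]\label{fact:chernoff}
Consider independent finite random choices and $n^{O(1)}$ sums, each having at most one term in $[0,b]$ per choice. In time nearly linear in the description of the sums, one can find an outcome in which every sum of mean $\mu$ is within $O(\sqrt{b\mu\log n}+b\log n)$ of $\mu$.
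\end{fact}

\begin{fact}[\cite{LS21}]\label{fact:cut}
There is $\alpha=\Ot(1)$ with the following property. Given a connected multigraph on $Y$ with multiplicities at most $z\le n^{O(1)}$, and $\phi\le1$, one can compute in $O(q)$ time per distinct edge a partition $(Y_1,Y_2)$ with $e(Y_1,Y_2)\le\alpha\phi z\min(|Y_1|,|Y_2|)$. Either both parts have size at least $|Y|/3$, or $|Y_1|\ge|Y|/2$ and $Y_1$ induces a graph of expansion $\phi z$.
\end{fact}

\begin{fact}[Cut-matching game~\cite{KKOV07,CGL20}]\label{fact:game}
On an even number $N\le n^{O(1)}$ of points, there is a strategy with $O(\log n)$ rounds and running time $\Ot(qN)$ that in each round names two disjoint sets of equal size and receives an arbitrary perfect matching between them, such that the union of the matchings has expansion $\Omt(1)$.
\end{fact}

\paragraph{Batches and Buckets.} Every data structure below receives at most $r$ batches of operations. Quantities that refer to ``the current batch'' are reset by time stamps. Some rules keep items in \emph{buckets}~\cite{BS80}. Bucket $i$ holds at most $2^i$ items. A new item is merged with buckets $0,\dots,i$ for the least $i$ for which they all fit into bucket $i$, which is then \emph{rebuilt}. Items may leave at any time. Each batch starts its own $O(\log n)$ buckets, and the total size of its rebuilt buckets is $O(\log n)$ times its number of arrivals.

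\paragraph{Colors.} Let $k=\lceil\log_q n\rceil=O(1)$. Give each vertex $v$ a distinct polynomial $f_v$ over $\mathbb F_q$ of degree at most $k$ with zero constant term, and a \emph{shift} $\gamma_v\in\mathbb F_q$, initially $0$. There are $q^2$ \emph{colors}, and $v$ has the $q$ colors $(j,f_v(j)+\gamma_v)$ for $j\in\mathbb F_q$. Whatever the shifts are, two vertices share at most $k$ colors. Let $S$ be a multiset of vertices with multiplicities at most $\mu$, and let $S_\chi$ be its part of color $\chi$. Counting pairs gives
\begin{equation}\label{eq:colors}
\textstyle\sum_\chi|S_\chi|^2\le \mu q|S|+k|S|^2 .
\end{equation}

\paragraph{Balancing Flows.} A \emph{network} is a directed multigraph on at most $2n$ nodes with integer \emph{supplies} $s(v)$. A \emph{flow} is a set $F$ of arcs. The \emph{load} of $v$ is $s(v)+\mathrm{in}_F(v)-\mathrm{out}_F(v)$. An update inserts or deletes an arc, or changes a supply by one. The next lemma is proved in Appendix~\ref{app:balance}.

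\begin{lemma}\label{lem:balance}
Let $\eta\le1$ and $\lambda\ge100\eta^{-1}\log n$. Start with $F=\emptyset$ in a network of maximum degree $\Delta$ that has no positive supply. Without preprocessing, one can support updates and calls to \Settle. A call changes $F$ by \emph{moves}, each of which removes an arc or adds an arc whose tail has positive load. It ends in one of two ways.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item \emph{Success.} All loads are at most $\lambda$, tails of arcs in $F$ have positive load, and every walk in $F$ has length $O(\eta^{-1}\log n)$.
\item \emph{Obstruction.} It returns nonempty sets $U\subseteq U'$ of nodes of positive load with $|U'|\le(1+\eta)|U|$ and
\begin{equation}\label{eq:obs}
s(U')\ge\tfrac\lambda2|U'|+e(U,\overline{U'}).
\end{equation}
\end{enumerate}
There are $O(\eta^{-1}\log n)$ moves in total per supply increment or deletion of an arc of $F$. The total time is $\Ot(1+\Delta/(\eta\lambda))$ per update or move, plus $\Ot(|U'|+1/\eta)$ per obstruction. Arcs outside $F$ may be inserted and deleted even during a call.
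\end{lemma}

We also need a \emph{warm start}. Suppose an earlier batch left a flow $F_0$ with loads at most $\lambda_0\ge0$. Apply the lemma with the arcs of $F_0$ reversed, taking as the supply of each node its load minus $\lambda_0$. Deleting an arc of $F_0$ then changes two supplies. Success gives a flow $F_0\triangle F$ with loads at most $\lambda_0+\lambda$. Written in terms of the original network, \eqref{eq:obs} implies
\begin{equation}\label{eq:warm}
s(U')+\mathrm{in}_{F_0}(U'\sm U)\ge\tfrac\lambda2|U'|+e(U,\overline{U'}).
\end{equation}

\section{Warm-Up: A Simple Algorithm for Small Degrees}\label{sec:warm}

The recursion needs a more general problem.

\begin{definition}
A \emph{$(\Delta,d,C)$-instance}, where $Cd\le\Delta$, consists of a simple graph of \emph{real edges} and a simple digraph of \emph{supply edges} on the same vertices. Real degrees are at most $\Delta$ and out-degrees are at most $d$. Every in-degree is $0$ or lies in $[Cd,2Cd]$. A vertex of positive in-degree is \emph{hungry}, and its in-neighbors are its \emph{suppliers}. A \emph{solution} is a matching of edges of either kind that matches every hungry vertex and an endpoint of every real edge.
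\end{definition}

The degree conditions are required only between batches, so we always apply all the updates of a batch first. A batch may delete an edge and insert a new parallel one. Throughout, $C\ge n^{\eps^3}$.

\begin{lemma}\label{lem:warm}
Starting with no edges, a solution of a $(\Delta,d,C)$-instance can be maintained over $r$ batches so that a batch of $t$ updates takes $\Ot(t\Delta)$ time.
\end{lemma}

We keep vertex-disjoint bipartite subgraphs called \emph{blocks}, each with a \emph{rank}. In this section a block is a single supply edge. It disappears when the edge is deleted or one of its vertices is removed. Every vertex has a \emph{class}, initially $0$. Its \emph{height} is the larger of its class and the rank of its block, if it has one. A supplier of $v$ is \emph{eligible} if its height is below the class of $v$.

\begin{invariant}\label{inv:rank}
The two sides of a block have equal size. In a block of rank $p\ge1$, one side has class $p$ and the other side has classes below $p$. In a block of rank $0$, all classes are $0$.
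\end{invariant}

\paragraph{Rule 1 (Classes).} A vertex $v$ is \emph{touched} when a supply edge into $v$ is updated, and when a supplier of $v$ changes its class, joins a block, or leaves one. When $v$ has been touched $Cd/(16rq)$ times in the current batch since its last refresh, it is \emph{refreshed}. Its class becomes $0$ if it is not hungry. Otherwise its class becomes the least $p\ge1$ such that at most half of its suppliers have height at least $p$. If the class changes, $v$ is removed from its block.

\begin{claim}\label{clm:class}
When no refresh is pending, exactly the hungry vertices have positive class, each of them has at least $Cd/3$ eligible suppliers, and all classes are at most $P:=2/\eps^3$.
\end{claim}
\begin{proof}
Becoming or ceasing to be hungry takes $Cd$ touches in one batch. Every vertex has been touched at most $Cd/(16q)$ times since its last refresh. This gives the first two statements. It also shows that a vertex of class above $p\ge1$ has at least $Cd/4$ suppliers of height at least $p$. Let $N_p$ count the vertices of class at least $p$. By Invariant~\ref{inv:rank}, at most $2N_p$ vertices have height at least $p$, and each supplies at most $d$ vertices. Hence $N_{p+1}\le 8N_p/C$.
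\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:warm}]
When no refresh is pending and a hungry vertex $v$ is in no block, take an eligible supplier $w$ and remove it from its block. Make $wv$ a block whose rank is the class of $v$. On the vertices outside blocks, keep a maximal matching of real edges by scanning neighborhoods.

Consider any moment of a batch. Let $f$ be the number of refreshes so far. Let $x_p$ and $y_p$ be the numbers of times a vertex has joined and left a block of rank $p$, and let $x=\sum x_p$ and $y=\sum y_p$. A block is destroyed only by a deletion, a refresh, or the creation of a block of higher rank. So $y_p\le2(t+f+\sum_{j>p}x_j)$. A hungry vertex of class $p$ outside the blocks has, in this batch, been refreshed or left a block of rank at least $p$. So $x_p\le2(f+\sum_{j\ge p}y_j)$.

As $P$ is a constant, downward induction on $p$ gives $x+y=O(t+f)$. Counting touches gives $f\le(16rq/C)(t+x+y+f)$. Thus $x+y+f=O(t)$, and each of these events costs $\Ot(\Delta)$ time.
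\end{proof}

\section{An $O(n^\eps)$-Update-Time Dynamic Algorithm}\label{sec:main}

We first reduce Theorem~\ref{thm:main} to a statement about batches, following~\cite{NS17,JS21}.

\begin{lemma}\label{lem:batch}
Starting from the empty graph, a maximal matching can be maintained deterministically over $r-1$ batches so that a batch of $t$ updates takes $t\cdot n^{O(\eps)}$ time.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $b=\lceil n^{2\eps}\rceil$ and $L_i=b^{r-1-i}$ for $1\le i\le r-1$. Then $L_1\ge n^2$ and $L_{r-1}=1$. For each multiple $s$ of $L_i$, we compute a \emph{version} $V_i(s)$ of the memory of Lemma~\ref{lem:batch} that represents the graph after $s$ updates.

The version $V_1(s)$ is obtained from the empty memory by one batch that inserts all edges. These are read from a lagging copy of the graph, which we advance by $L_1$ logged updates as part of the same task. For $i>1$, let $s'$ be the largest multiple of $L_{i-1}$ with $s'\le s-L_{i-1}$. We obtain $V_i(s)$ from $V_{i-1}(s')$ by one batch with the net effect of the fewer than $2bL_i$ updates in between. Versions with $s'\le 0$ are empty. A version stores a pointer to its parent and a search tree of the cells it has written. Reading a cell thus takes $O(\log n)$ time and leaves the parent intact.

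We spread the work for $V_i(s)$ evenly over updates $s,\dots,s+L_i-1$. Its parent is ready by then, and each update pays $b\cdot n^{O(\eps)}$ per level. The version $V_{r-1}(s)$ is finished during update $s$ and answers the lookups. A version at level $i$ is erased in the background once it is unreachable, which happens within $O(L_i)$ updates.

The level-$i$ ancestor of the current version changes once per $L_i$ updates. Two consecutive matchings differ only in cells written by ancestors that changed. This gives the amortized bound on adjustments.
\end{proof}

Let $K=n^\eps$. For a $(\Delta,d,C)$-instance, set
\[
g=KC,\qquad \Delta'=\Delta/K,\qquad d'=d/g,\qquad C'=C/q^3,\qquad \theta=\Delta'/(3r).
\]

\begin{lemma}\label{lem:reduce}
Suppose $d>K^{10}$, $n^{\eps^3}\le C'\le C\le n^{2\eps^3}$, and $\Delta/d\le n^{3\eps^2}$. Over $r-1$ batches, one can turn each batch of $t$ updates to a $(\Delta,d,C)$-instance into a batch of $t\cdot n^{O(\eps^2)}$ updates to a \emph{reduced} $(\Delta',d',C')$-instance. Given the $t'$ changes to a solution of the reduced instance, one can update a solution of the original instance. The total time for the batch is $t\cdot n^{O(\eps)}+O(\Gamma t')$.
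\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:batch}]
View the graph as an instance with no supply edges, where $\Delta=n$, $C=n^{2\eps^3}$, and $d=n/C$. Apply Lemma~\ref{lem:reduce} until $d\le K^{10}$. There are at most $1/\eps$ levels. Each divides $C$ by $q^3\le n^{\eps^7}$ and multiplies $\Delta/d$ by $C$, so the hypotheses keep holding. The last instance has $\Delta=n^{O(\eps)}$, and we use Lemma~\ref{lem:warm} on it. The number of changes to a solution is at most the time spent on it. The total time is therefore $t\cdot n^{O(\eps)}(\Gamma n^{O(\eps^2)})^{1/\eps}=t\cdot n^{O(\eps)}$.
\end{proof}

It remains to prove Lemma~\ref{lem:reduce}. We now use the following blocks, always with $D=d'$. They are constructed in Section~\ref{sec:blocks}.

\begin{lemma}\label{lem:blocks}
Let $G$ be a simple bipartite graph of maximum degree $\Delta$ with $|E(G)|\ge2D|V(G)|$ and $D\ge q^{20}$. In time $\Gamma|E(G)|$ one can find vertex-disjoint subgraphs, called blocks, and new shifts for their vertices, called \emph{members}. There are at least $|E(G)|D/(\Gamma\Delta^2)$ members in total, and at least $D/\Gamma$ on each side of each block.

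Each block supports $r-1$ batches of edge deletions and vertex removals. In response, members \emph{leave}; these include the removed ones. A batch ends by specifying changes to an \emph{absent set} $Y$ of members. This set must have equally many vertices on both sides and be contained in a union of at most $\log^3n$ colors. Let $\kappa$ be the number of removals so far in the batch, plus $1/D$ times the number of deletions.
\begin{enumerate}[label=(B\arabic*),itemsep=0pt]
\item The two sides always have equally many members. If they started with $N$ each, then either both are empty or each has at least $N/(4q)$ members of color $(0,0)$.
\item At most $\Gamma\kappa$ members have left so far in the batch.
\item At the end of the batch, the block holds a perfect matching of its members outside $Y$. The batch takes time $\Gamma D\kappa$, plus $\Gamma$ per change to $Y$.
\end{enumerate}
\end{lemma}

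\subsection{The Data Structure}

Ranks, classes, and heights are as in Section~\ref{sec:warm}, and we keep Invariant~\ref{inv:rank}. We add the following information.
\begin{itemize}[itemsep=2pt]
\item When a block with $N$ members per side is created, each side is split into $\lfloor N/g\rfloor$ \emph{groups} of at most $2g$ vertices. Each group has a \emph{slot}, which is a member of color $(0,0)$ on the same side. Slots are distinct, and a slot need not belong to its group.
\item Members other than slots are \emph{covered}. All other vertices are \emph{uncovered}. The \emph{target} of a covered vertex is the slot of its group. An uncovered vertex is its own target.
\item Each uncovered vertex of class $0$ is \emph{light} or \emph{heavy}. The \emph{heads} are the heavy vertices and the uncovered hungry vertices.
\item Each head $v$ has \emph{selected} edges $wv$ of the instance. We call $w$ the \emph{source} of such an edge. The target of the edge is the target of $w$.
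\end{itemize}
The reduced instance contains the real edges between light vertices. For each selected edge, it also contains a supply edge from the target to the head.

\begin{invariant}[Core Invariant]\label{inv:core}
At the end of every batch:
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item each light vertex has at most $\Delta'$ light real neighbors;
\item each head has between $C'd'$ and $2C'd'$ selected edges, whose targets are distinct and differ from the head;
\item each vertex is the target of at most $d'$ selected edges;
\item the sources of selected edges that are covered lie in a union of $O(\log^2n)$ colors.
\end{enumerate}
\end{invariant}

By (i)--(iii) the reduced instance is valid, and its hungry vertices are the heads. We show next how to lift a solution $M'$ of it.

Replace each supply edge of $M'$ by the selected edge that it stands for. In each block, make one vertex absent for each group. If the slot of the group is matched in $M'$ through a selected edge with a covered source, this vertex is the source. Otherwise it is the slot. The absent vertices are distinct, and both sides have equally many. By (iv) they form a legal absent set. Now add the perfect matchings of the blocks.

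The result is a matching. It matches every covered vertex and every vertex matched by $M'$, and in particular every head. So all hungry vertices are matched, and the only real edges that could be missed join two light vertices. These are edges of the reduced instance, so they are not missed either. By (B3), each change to $M'$ costs $O(\Gamma)$ time.

\subsection{The Update Algorithm}

A head is \emph{active} if it is choosing new selected edges in the current batch, and \emph{passive} otherwise. Every batch starts with all heads passive. A head discards its selected edges when it becomes active or stops being a head.

We apply the updates and forward the deletions to the blocks. We then apply Rule~1 and the three rules below until none is pending, always giving priority to the rule with the lowest number.

\paragraph{Rule 2 (Slots).} A group requests a slot when it is created and when its slot leaves the block. It also requests one when its slot has gained $d'$ new edges in the current batch since being chosen. Requesting groups are kept in buckets. When a bucket is rebuilt, each of its groups gets $g/(8q)$ private candidates of color $(0,0)$ that are not slots of groups outside the bucket. There are enough of them by (B1). We use Fact~\ref{fact:chernoff} to choose one candidate per group as if uniformly at random. Here we control, for every vertex, the number of its real, outgoing, and incoming edges that lead to chosen candidates.

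Charge an edge at a slot to its other endpoint if it existed when the slot was chosen, and to the slot otherwise. There are $O(\log n)$ buckets over all batches, and each slot has at most $rd'$ later edges. Hence, when no rule is pending, each vertex is charged
\begin{equation}\label{eq:slots}
\Ot(q\Delta/g)\text{ real edges},\quad \Ot(qd/g)\text{ outgoing edges},\quad\text{and }\Ot(qCd/g)\text{ incoming edges}.
\end{equation}

\paragraph{Rule 3 (Light and Heavy).} The \emph{available} edges of a light or heavy vertex are its real edges to uncovered vertices of class $0$. A vertex is \emph{examined} whenever it becomes an uncovered vertex of class $0$. It is then made heavy and active if it has at least $\theta$ available edges, and light otherwise. An active heavy vertex with fewer than $\theta$ available edges becomes light. A light vertex becomes heavy and active when it has $2\theta$ light--light edges that appeared as such in the current batch.

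A light vertex thus has at most $\theta+2r\theta\le\Delta'$ light neighbors, which is Invariant~\ref{inv:core}(i).

\paragraph{Rule 4 (Activation).} A selected edge is \emph{lost} when it is deleted, and when its source joins a block, leaves a block, or changes its target. A passive head that has lost $C'd'/(2r)$ edges in the current batch is \emph{renewed}. It is examined if it is heavy, and activated if it is hungry. An uncovered hungry vertex is also activated when it is refreshed, becomes uncovered, or leaves a block. Activation does not change its class.

Active hungry heads are kept in buckets, and each has a chosen color. Its \emph{available} edges are those from eligible suppliers of that color. When a bucket is rebuilt, each head in it has a set $S$ of at least $Cd/3$ eligible suppliers. By~\eqref{eq:colors} and the Paley--Zygmund inequality, a constant fraction of the colors satisfy $|S_\chi|\ge|S|/(2q)$. So we can greedily serve the bucket with $O(\log n)$ colors. Until its next refresh, an active hungry head then has at least $Cd/(6q)-Cd/(16q)\ge Cd/(10q)$ available edges.

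\paragraph{Selecting Edges.} Each batch starts a new network for Lemma~\ref{lem:balance}, with $\lambda=d'/r$ and $\eta=1/(8rC')$. It has a node of supply $2C'd'$ for each active head, and a separate node of supply $0$ for each target. There is one arc from a head to each target, other than the head itself, of the sources of its available edges. When no rule is pending, we bring the network up to date and call \Settle.

\smallskip\noindent\emph{\textbf{Case 1:} success.} Each active head selects one available edge for each of its arcs in the flow, and the batch ends. The head has between $2C'd'-d'$ and $2C'd'$ selected edges. It loses at most $C'd'/2$ of them before it is renewed, which gives Invariant~\ref{inv:core}(ii). Each batch adds at most $d'/r$ edges at a target and uses $O(\log^2n)$ colors. This gives (iii) and (iv).

\smallskip\noindent\emph{\textbf{Case 2:} an obstruction.} Let $S$ be the heads in $U$, and let $T$ be the targets in $U'$. By~\eqref{eq:obs},
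\[
2C'd'|S|\ge\tfrac{d'}{4r}|U'|+e(S,\overline T).
\]
So $|T|=O(C'|S|)$, and half of the heads in $S$ have at most $4C'd'$ arcs that avoid $T$. Among these, choose a set $S'$ of $\Omega(|S|)$ heads of a common class $p$.

\begin{claim}\label{clm:dense}
The available edges of $S'$ contain a bipartite graph $G$ without slots, with one side inside $S'$, such that $|E(G)|\ge2d'|V(G)|$ and $|E(G)|\ge d'|S'|$.
\end{claim}
\begin{proof}
Suppose $p=0$. Each head in $S'$ has at least $\theta-4C'd'\ge\theta/2$ available edges to $T$. These are at least $\theta|S'|/4$ edges on $O(C'|S'|)$ vertices. By~\eqref{eq:slots}, only $\Ot(C'|S'|q\Delta/g)=\Ot(\theta|S'|/q^2)$ of them meet slots. Choose a subset of $S'$ greedily so that half of the others have exactly one endpoint in it. The density is $\Omega(\theta/C')\gg d'$.

Suppose $p\ge1$. At most $2g+1$ vertices have any given target. So each head in $S'$ has at least
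\[
Cd/(10q)-(4C'd'+1)(2g+1)\ge Cd/(20q)
\]
available edges whose targets are in $T$. These edges have $O(gC'|S'|)$ sources, all of class below $p$. By~\eqref{eq:slots}, the number that meet slots is $\Ot(gC'|S'|\cdot qd/g+|S'|qCd/g)=\Ot(|S'|Cd/q^2)$. The rest have density $\Omega(Cd/(qgC'))=\Omega(q^2d')$.
\end{proof}

We apply Lemma~\ref{lem:blocks} to $G$ and give the new blocks rank $p$. A new member may belong to an old block, in which case we first remove it from there. This happens only to eligible suppliers, so the old block has rank below $p$. Invariant~\ref{inv:rank} is preserved, and we return to the rules.

\subsection{The Analysis}

Fix a batch of $t$ updates and any moment in it. Define $x_p,y_p,x,y$ as in Section~\ref{sec:warm}. Let $f$ count the refreshes and renewals so far, and let $h$ count the slots chosen. Blocks are created only when no refresh is pending, so all ranks are at most $P$.

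\begin{claim}\label{clm:events}
The numbers $x,y,f,h$, and the number of changes between light and heavy, are at most $Ct/d'$.
\end{claim}
\begin{proof}
By (B2), and by counting the requests in Rule~2,
\[
y_p\le\Gamma\Big(t/d'+f+\sum_{j>p}x_j\Big),\qquad h=\Ot(t/d'+y+x/g).
\]
One side of a new block of rank $p$ consists of active heads of class $p$ that were in no block. For $p\ge1$, such a head has been refreshed, renewed, or has left a block, in this batch and since it last joined one. In the last case, unless its class changed in a refresh, the block had rank at least $p$ by Invariant~\ref{inv:rank}. Hence
\[
x_p\le2\Big(f+\sum_{j\ge p}y_j\Big)\qquad(p\ge1).
\]
For $p=0$, let $a\le y+h+f$ be the number of examinations, and let $c$ be the number of changes from light to heavy. A vertex becomes light at most $a+c$ times, since only active heavy vertices do so without being examined. Each time it creates fewer than $\theta$ light--light edges. Each of the $c$ changes destroys $2\theta$ such edges created in this batch. Thus $2\theta c\le t+\theta(a+c)$, and
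\[
x_0\le2(a+c)=O(t/d'+y+h+f).
\]
There are at most $t+d(x+y+f)$ touches. By Invariant~\ref{inv:core}(iii), at most $t+O(d')(x+y+h)$ selected edges are lost. Therefore
\[
f=O\big(t/d'+(x+y+h+f)/C'\big).
\]

Put $W=t/d'+f+x/g$. The first four bounds give $x_p+y_p=\Ot(\Gamma)\big(W+\sum_{j>p}(x_j+y_j)\big)$ for every $p$. Hence $x+y+h\le\Ot(\Gamma)^{P+2}W\le n^{3\eps^4}W$. Since $g\ge C'\ge n^{\eps^3}$, the last bound gives $W=O(t/d')+o(W)$. So $W=O(t/d')$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:reduce}]
Call the things counted in Claim~\ref{clm:events} \emph{events}. Each update causes $O(1)$ changes to the reduced instance, and each event causes $O(\Delta')$. Since $\Delta'/d'=C\Delta/d$, the reduced batch has size $t\cdot n^{O(\eps^2)}$.

Each event causes $\Ot(q^2g\Delta)$ bookkeeping work and network updates, including its share of the rebuilt buckets. The network has degrees $O(g\Delta)$, so a network update costs $n^{O(\eps)}$ by Lemma~\ref{lem:balance}. Handling an obstruction takes $\Delta|S|\,n^{O(\eps)}$ time. By Claim~\ref{clm:dense} and Lemma~\ref{lem:blocks}, it produces at least $|S|/n^{O(\eps)}$ joins, which are events. In particular the batch terminates. By (B3), the blocks take $\Gamma\cdot O(t+t')$ time, plus $O(\Gamma d')$ per event. As $\Delta/d'=n^{O(\eps)}$, the total is $t\cdot n^{O(\eps)}+O(\Gamma t')$.
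\end{proof}

\section{Maintaining Perfect Matchings in Blocks}\label{sec:blocks}

We prove Lemma~\ref{lem:blocks} in four steps. We find nearly regular expanders, prune them as edges are deleted, sparsify them, and search the sparse graphs for alternating cycles. Let $\rho=q^{-2}$.

\subsection{Finding Nearly Regular Expanders}

The irregularity must be much smaller than the conductance, so an expander decomposition alone does not suffice.

\begin{lemma}\label{lem:extract}
Let $G$ be as in Lemma~\ref{lem:blocks}, and let $z=Dq^7$. In time $\poly(q)|E(G)|$ one can find disjoint vertex sets $X$ of total size $\Omt(|E(G)|D/\Delta^2)$, and on each a multigraph made of copies of edges of $G$. It has multiplicities $\Ot(q^7)$, degrees at most $z$, and expansion $\phi z$ with $\phi=\Omt(1)$. Moreover $\sum_{v\in X}(z-\deg v)\le2\rho z|X|$.
\end{lemma}
\begin{proof}
We work with weights $w_e$, which become multiplicities $zw_e$. A \emph{piece} is a weighted subgraph on a set $Y$ in which every weighted degree $p_v$ is at most $1$. Its \emph{mass} is $\nu=\sum_e w_e$. With $\omega=1000\log n/D$, its \emph{value} is
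\[
\Phi(Y)=\sum_e w_e\ln\frac{\omega}{w_e|Y|^{1/\ln n}}-|Y|.
\]

\emph{Normalizing a piece.} Replace $w_{uv}$ by $w_{uv}/(p_up_v)$, rounded down to a multiple of $1/z$. Discard the edges whose logarithm in $\Phi$ becomes negative, and keep each vertex $v$ with probability $p_v$. In all our uses, $\nu=\Omt(D)$ and the new weights lie in $[1/D,\omega]$. So the logarithms lie in $[0,\ln n]$, and rounding changes a weight by a factor $1-O(q^{-7})$.

The expected number of kept vertices is $2\nu$. The expected degree of a kept vertex is at most $1$. We use Fact~\ref{fact:chernoff} to control four kinds of sums: the degree of each vertex, its contribution to $\Phi$, the number of kept vertices, and the total expected contribution of the kept vertices on one side. The errors are $\Ot(\sqrt\omega)$ per kept vertex and $\Ot(\sqrt\nu)$ overall. We then delete edges at vertices of degree above $1$. Since $D\ge q^{20}$, the new piece has value at least
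\begin{equation}\label{eq:norm}
\sum_{uv}w_{uv}\ln\frac{\omega p_up_v}{w_{uv}|Y|^{1/\ln n}}-(2+\rho^3)\nu .
\end{equation}

\emph{The first piece.} Repeatedly delete vertices of degree below $D$. Half of the edges remain. Let $B$ be the larger side, so that $|B|\ge|E(G)|/(2\Delta)$. Keep $D$ edges at each vertex of $B$. Vertices of the other side that now have degree below $D/2$ account for at most half of these edges. So for some $\Delta_1\ge D$, those with degree in $[\Delta_1/2,\Delta_1)$ have at least $D|B|/(4\log n)$ edges.

Give these edges weight $1/\Delta_1$. The mass $\nu_0$ is $\Omt(|E(G)|D/\Delta^2)$. It is also $\Omt(D)$, because $G$ is simple. Normalize this piece. For an edge $ab$ with $b\in B$, we have $p_ap_b/w_{ab}\ge\deg(b)/2$. By~\eqref{eq:norm} and the convexity of $s\ln s$, the new value is at least $\nu_0(\ln\frac{1000}{8e}-2-\rho^3)\ge\nu_0$. At most $3\nu_0$ vertices are left.

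\emph{Improving the pieces.} Split pieces into connected components, and discard those with $\nu<|Y|/\ln n$. This does not lower the total value. As $\nu\le\omega|Y|^2$, the remaining pieces have mass $\Omt(D)$. Take an unfinished piece $Y$.

If $\sum_v(1-p_v)\ge\rho|Y|/4$, normalize it. By~\eqref{eq:norm}, the value rises by at least
\[
\sum_v(p_v\ln p_v+1-p_v)-\rho^3\nu\ \ge\ \tfrac12\sum_v(1-p_v)^2-\rho^3|Y|\ =\ \Omega(\rho^2|Y|).
\]
Otherwise apply Fact~\ref{fact:cut} with $\phi=1/(100\alpha\ln^2n)$. If $|Y_2|\le\rho|Y|$, the piece is finished, and $X=Y_1$ has the required properties. If not, split the piece along the cut. The smaller part has some size $s\ge\rho|Y|$ and mass at least $s/4$. Each of its logarithms rises by at least $\ln2/\ln n$, while the cut edges contributed at most $\alpha\phi s\ln n$. Again the value rises by $\Omega(\rho^2|Y|)$.

The total value never exceeds $3\nu_0\ln n$. So the processed pieces have total size $\Ot(\nu_0/\rho^2)$. A piece has at most $D|Y|$ edges and $D\nu_0\le|E(G)|$, which gives the running time. At the end the total value is at least $\nu_0$, so the finished pieces have total size at least $\nu_0/\ln n$.
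\end{proof}

\subsection{Pruning}

Let a multigraph on $X$ have degrees at most $z$ and expansion $\phi z$, where $\phi=\Omt(1)$. Each vertex $v$ has a number $\loss(v)$. It starts at a value in $[0,z-\deg v]$ and grows by one whenever $v$ loses an edge. The \emph{damage} of a batch is twice its number of edge deletions. The first batch also includes the initial losses.

\begin{lemma}\label{lem:prune}
Suppose the total damage is at most $\zeta^2z|X|$. One can prune vertices, together with their edges, so that after each deletion the surviving set $X'$ satisfies
\begin{equation}\label{eq:prune}
e(Q,X'\sm Q)-\loss(Q)\ge\psi z\min(|Q|,|X\sm Q|)-\zeta z|Q|\qquad\text{for all }Q\subseteq X',
\end{equation}
where $\psi=\Omt(1)$. At any moment, the number of vertices pruned in the current batch is $\Ot(1/z)$ times its damage so far. The time is $n^{o(1)}$ times that damage.
\end{lemma}
\begin{proof}
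By duplicating all edges we may assume $z\ge\zeta^{-2}$. Let $u=(100/\phi)^{r}$, $u_i=u(\phi/100)^i$, and $\psi_i=\phi u_i/(3u)$. Replace each edge by $u$ arcs in each direction. In batch $i$, give $v$ the supply $(u+u_i)\loss(v)$. Use Lemma~\ref{lem:balance} with a warm start, $\lambda=\zeta z$, and $\eta=u_i/u$. This is allowed, since lowering $u_{i-1}$ to $u_i$ only lowers the loads. Whenever an obstruction appears, prune $U'$.

On success all loads are at most $i\lambda$. Fix $Q$, and write $e=e(Q,X'\sm Q)$ and $l=\loss(Q)$. The flow gives $ue\ge(u+u_i)l-i\lambda|Q|$. The initial expansion gives $e+l\ge\phi z\min(|Q|,|X\sm Q|)$. Adding $u_i/2$ times the second inequality to the first yields~\eqref{eq:prune} with $\psi=\psi_i$. With $\psi_0$, it holds before the initial losses are counted.

For an obstruction, \eqref{eq:warm} and $\loss(v)\le z$ give
\[
e(U',X'\sm U')-\loss(U')\le(u_i/u+2\eta)z|U'|\le0.1\psi_{i-1}z|U'|.
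\]
The left side is the amount by which pruning $U'$ changes the total loss of the survivors. Let $\Pi$ be the set pruned so far in this batch, and let $\Lambda$ be the damage so far. The total loss of the survivors has thus grown by at most $\Lambda+0.1\psi_{i-1}z|\Pi|$. It has grown by at least the left side of~\eqref{eq:prune} for $Q=\Pi$, evaluated at the start of the batch. Hence $|\Pi|\le2\Lambda/(\psi_{i-1}z)$, provided that $|\Pi|\le|X|/2$.

This proviso holds by induction. The batch has made $\Ot(\Lambda+z|\Pi|)=\Ot(\Lambda)$ supply increments, so by~\eqref{eq:obs} the next obstruction has size $\Ot(\Lambda/\lambda)=o(|X|)$. The running time follows from Lemma~\ref{lem:balance}.
\end{proof}

\subsection{Sparsification}

Consider a bipartite multigraph with sides $A$ and $B$. For $S\subseteq A$, let $\langle S\rangle=\min(|S|,|A\sm S|)$. Call the graph \emph{$z$-good} if the following hold for some $\xi=n^{-\Omega(1)}$, $\beta=O(\zeta)$, and $\psi=\Omt(1)$ with $\psi\le1/2$.
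\begin{enumerate}[label=(G\arabic*),itemsep=0pt]
\item All degrees are $\Ot(z)$, and all multiplicities are $\Ot(q^7)$.
\item Each $a\in A$ has at most $\xi z$ edges to the vertices of any one color.
\item $e(S,B\sm T)\ge z\big((1-\beta)|S|+\psi\langle S\rangle-|T|\big)$ for all $S\subseteq A$ and $T\subseteq B$.
\end{enumerate}

\begin{lemma}\label{lem:sparse}
Let $z'=z/q\ge q^{10}$. Suppose a graph is $z$-good at the end of each batch. The first batch creates it. Later batches insert and delete edges and delete vertices, and both sides keep their initial size up to a factor of two. Then one can maintain a spanning $z'$-good subgraph. Each batch takes $\poly(q)$ time and makes $n^{o(1)}$ changes to the subgraph per edge update.
\end{lemma}

We first show how to maintain subgraphs with prescribed degrees.

\begin{claim}\label{clm:degrees}
Let each $a\in A$ have a nondecreasing demand $\dem(a)\in[0,2z']$. Suppose that at the end of each batch, $\dem(S)\le z'((1-\beta-\zeta)|S|+\psi\langle S\rangle)$ for all $S\subseteq A$. Put $\lambda'=r\zeta z'$. One can maintain a subgraph in which $\dem(a)-\lambda'\le\deg(a)\le\dem(a)$ on $A$ and $\deg(b)\le z'+\lambda'$ on $B$. Each $a\in A$ has $O(\xi^{1/3}z')$ edges of this subgraph to any one color. Each batch takes $\poly(q)$ time and makes $n^{o(1)}$ changes per edge update or unit of new demand.
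\end{claim}
\begin{proof}
Direct the edges from $A$ to $B$. Give $a$ the supply $\dem(a)$ and $b$ the supply $-z'$. Use Lemma~\ref{lem:balance} with a warm start, $\lambda=\zeta z'$, and $\eta=\zeta/8$.

For each $a$ and each color, count the arcs from $a$ to that color that this batch has added to the flow and not removed again. \emph{Mark} the pair when the count reaches $2\xi^{1/3}z'$, and unmark it when the count falls to $\xi^{1/3}z'$. Unused arcs from $a$ to a marked color are taken out of the network. This enforces the bound on colors and costs $\poly(q)$ time per move. Since moves add arcs only at positive load, at most $2z'$ arcs are counted at $a$. By~\eqref{eq:colors}, at most $O(\xi^{-2/3})$ colors are marked at $a$. By (G2), $a$ is missing only $O(\xi^{1/3}z)\le\zeta z$ arcs.

Success gives the degree bounds. Suppose there is an obstruction, and let $S=U\cap A$ and $T=U'\cap B$. Each node of $U'\sm U$ adds at most $2z'$ further to the left side of~\eqref{eq:warm}. So the network has fewer than $\dem(S)-z'|T|$ arcs from $S$ to $B\sm T$, and in particular this quantity is positive. By (G3) the network has at least
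\[
z\big((1-\beta-\zeta)|S|+\psi\langle S\rangle-|T|\big)\ge\dem(S)-z'|T|
\]
such arcs, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sparse}]
The output is the union of a static \emph{base} and a dynamic \emph{repair} subgraph. In verifying (G3) we may assume $|T|\le2|S|$, since otherwise its right side is negative.

\emph{The base.} Let $F_0$ be given by Claim~\ref{clm:degrees} for the uniform demand $d_0=\lfloor(1-\beta-\zeta)z'\rfloor$. Let $y$ be the largest even integer not above $\psi z'$. Play the game of Fact~\ref{fact:game} on $y$ copies of each vertex of $A$.

Suppose it names the sets $J$ and $J'$. Let $\sigma(a)$ be the number of copies of $a$ in $J$ minus the number in $J'$. Then $\sigma(S)\le y\langle S\rangle$, so the claim gives a subgraph $F_1$ for the demands $d_0+\sigma$. Direct $F_1\sm F_0$ from $A$ to $B$, and direct $F_0\sm F_1$ from $B$ to $A$. Decompose these arcs into cycles and paths so that no vertex both starts and ends a path. A vertex $a$ starts at least $\sigma(a)-\lambda'$ paths and ends at most $\max(-\sigma(a),0)+\lambda'$.

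Match $J$ to $J'$ in three steps. First pair copies of the same vertex. Next, for each path from $a$ to $a'$, pair a remaining copy of $a$ in $J$ with a remaining copy of $a'$ in $J'$, if both exist. Finally pair the rest arbitrarily.

If $j$ pairs lead from $S$ to $A\sm S$, then at least $j-2\lambda'|S|$ paths start in $S$ and end outside it. Indeed, each pair of the second step has its own path. A vertex with $i$ copies in $J$ left for the third step starts at least $i-\lambda'$ unused paths. Such a path can end at $a'\in A$ only if $a'$ had no copy left in $J'$, so each $a'$ ends at most $\lambda'$ of them. Switching $F_0$ along these paths raises the degree sum of $S$ by their number. It keeps the degrees in $B$ at most $z'+\lambda'$. So within $F_0\cup F_1$,
\[
e(S,B\sm T)\ge z'\big((1-O(\zeta))|S|-|T|\big)+j.
\]

Give this matching to the game. In the same way, compute a matching from $J'$ to $J$. The base is the union of $F_0$ and all the $O(\log n)$ subgraphs $F_1$. The directed matchings form an Eulerian digraph whose underlying graph has expansion $\Omt(1)$. So for each $S$, one of them has $j=\Omt(y\langle S\rangle)$. Thus the base satisfies (G3) for $z'$ with some $\psi_1=\Omt(1)$.

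\emph{The repair.} Let $Z(a)$ be the number of base edges at $a$ deleted since the base was built. The surviving base edges satisfy
\begin{equation}\label{eq:base}
e(S,B\sm T)\ge z'\big((1-O(\zeta))|S|+\psi_1\langle S\rangle-|T|\big)-Z(S).
\end{equation}
We rebuild the base and restart the repair in any batch with more than $\zeta z'|A|$ edge updates. That batch pays for the rebuilding, and we always have $Z(A)=O(\zeta z'|A|)$.

Choose $\psi_2=\Omt(1)$, at most $1$, so that $\psi_2Z(a)\le\psi z'$ always holds. Then $\psi_2Z(S)\le z'(\psi\langle S\rangle+O(\zeta)|S|)$; use the bound per vertex if $|S|\le|A|/2$, and the bound on $Z(A)$ otherwise. So Claim~\ref{clm:degrees} applies to the demands $d_0-c\zeta z'+\lfloor\psi_2Z(a)\rfloor$ for a suitable constant $c$. It maintains a repair subgraph with
\[
e(S,B\sm T)\ge z'\big((1-O(\zeta))|S|-|T|\big)+\psi_2Z(S).
\]
Add $\psi_2$ times~\eqref{eq:base} and divide by $1+\psi_2$. This gives (G3) for the union, with $\psi_1\psi_2/2$ in place of $\psi$. Properties (G1) and (G2) hold because the union consists of $O(\log n)$ subgraphs from the claim.
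\end{proof}

\subsection{Paths in Directed Expanders}

\begin{lemma}\label{lem:paths}
Consider an initially empty digraph with in- and out-degrees at most $\Delta$. It receives $r$ batches of operations: insertions and deletions of arcs and isolated vertices, and queries for a path between two vertices. Suppose that at each query and at the end of each batch, every set $S$ has at least $\psi\min(|S|,|\overline S|)$ outgoing arcs, where $\psi\le1$. Then each batch takes $\poly(q\Delta/\psi)$ time per operation.
\end{lemma}
\begin{proof}
We work in phases. Let $N$ be the number of vertices when a phase starts. If $N\le q^2$, we use breadth-first search. A phase ends once it has seen more than $\zeta^3\psi^2N/(q\Delta)$ updates within one batch. A new one starts at the next query or at the end of that batch.

\emph{Routing.} Any two disjoint sets of equal size can be matched by paths of length $h=O(\Delta\psi^{-1}\log n)$ that use each arc $\Ot(\Delta/\psi^2)$ times. To see this, start a round with $j$ unmatched sources. Greedily take paths of length at most $h$ from unmatched sources to unmatched sinks, and discard an arc once the round has used it $4h/\psi$ times. This takes $O(N\Delta h)$ time with an Even--Shiloach tree~\cite{ES81}.

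At most $\psi j/4$ arcs are discarded. Suppose more than $j/2$ sources remain. Then the balls around the remaining sources, and the reverse balls around the remaining sinks, grow by a factor $1+\psi/(2\Delta)$ per step until they exceed $N/2$. So another short path exists. Thus $O(\log n)$ rounds suffice.

\emph{Hubs.} Choose a set $R$ of $2\lceil N/(2q)\rceil$ \emph{hubs} and play Fact~\ref{fact:game} on it, routing each round in both directions. This gives an Eulerian digraph $W$ on $R$, with degrees $O(\log n)$ and undirected expansion $\Omt(1)$, whose arcs are paths. Delete an arc of $W$ when its path is broken, and prune $W$ by Lemma~\ref{lem:prune} with zero initial losses. The length of a phase keeps the damage within the limit of that lemma.

In the surviving graph, the numbers of arcs entering and leaving a set $Q$ differ by at most $\loss(Q)$. By~\eqref{eq:prune}, both are $\Omt(|Q|)$ if $Q$ contains at most half of the survivors. We can therefore find paths between surviving hubs recursively.

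\emph{Reaching a hub.} We describe paths to the hubs; paths from the hubs are symmetric. A vertex is \emph{anchored} if it is a surviving hub, or if it has an intact stored path to an anchored vertex. Between batches all vertices are anchored. In each batch or new phase, start a network with $u$ copies of every arc. Set $\eta=\psi/(16q\Delta)$, $\lambda=100\eta^{-1}\log n$, and $u=32q\lambda/\psi$. Anchored vertices have supply $-u\Delta$, and the others have supply $2\lambda$.

An obstruction contains no anchored vertex, so it misses at least $N/(2q)$ of the at most $2N$ vertices. At least $\psi|U'|/(4q)-\eta\Delta|U'|\ge\psi|U'|/(8q)$ arcs of the digraph then lead from $U$ out of $U'$. This contradicts~\eqref{eq:obs}. So \Settle\ succeeds, and every unanchored vertex has more outgoing than incoming flow. Following the flow leads to an anchored vertex in $O(\eta^{-1}\log n)$ steps.

At the end of the batch, store arc-disjoint paths of the flow, one for each unanchored vertex. Each ends at a hub or at a vertex anchored in an earlier batch. So a chain of stored paths has at most $r$ links, and each vertex lies on at most $ru\Delta+r$ stored paths. Deleting an arc or pruning a hub therefore unanchors only $\poly(q\Delta/\psi)$ vertices.

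\emph{Running time.} The work at one level of the recursion is $\poly(q\Delta/\psi)$ per operation. Each operation causes $n^{o(1)}\Delta/\psi^2$ operations at the next level, including its share of new phases. Paths returned from there are expanded by a factor $h$. Below the first level, $\Delta/\psi=\Ot(1)$, so both factors are $n^{o(1)}$. There are $O(\log_qn)=O(1)$ levels.
\end{proof}

\subsection{Putting the Pieces Together}

\begin{proof}[Proof of Lemma~\ref{lem:blocks}]
Each set $X$ from Lemma~\ref{lem:extract} becomes a block, and its creation counts as one extra batch. Its sides have size $\Omt(D)$ and differ by $O(\rho|X|)$. Use Fact~\ref{fact:chernoff} to choose shifts as if uniformly at random. We require that each vertex has at most $2z/q$ edges to each color, and that color $(0,0)$ takes up at least a $1/(2q)$ fraction of each side. The block keeps its own copy of these shifts.

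\emph{Members.} Apply Lemma~\ref{lem:prune} with $\loss(v)=z-\deg v$. To remove a vertex, delete its edges; by~\eqref{eq:prune} it is then pruned. The damage of a batch is $\Ot(z\kappa)$. If it exceeds $\rho z|X|$ in a batch after the creation, all members leave. In that case $\kappa=\Omt(\rho|X|)$.

Otherwise the members are the survivors that are not \emph{ghosts}. Whenever the sides have different numbers of members, we turn members of color $(0,0)$ on the larger side into ghosts. A ghost leaves the block but stays in our internal graph. It is always absent, and we ignore deletions of its edges. In total, $\Ot(\rho|X|)=o(|X|/q)$ vertices are pruned or become ghosts, which gives (B1). After the creation, there is at most one new ghost per pruned vertex, which gives (B2).

\emph{The surviving graph is $(z/2)$-good.} Let $A$ and $B$ be its sides, and let $Q=S\cup T$ with $|T|\le2|S|$. Then
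\[
2e(S,B\sm T)=e(Q,X'\sm Q)+\deg(S)-\deg(T)\ge e(Q,X'\sm Q)-\loss(Q)+z(|S|-|T|).
\]
So~\eqref{eq:prune} gives (G3). The same holds with the sides exchanged.

For each of the two orders of the sides, apply Lemma~\ref{lem:sparse} a constant number of times, until the scale $z'$ lies in $(q^{10},q^{11}]$. Let $H$ be the union of the two final subgraphs. It has degrees $\poly(q)$. Maintaining it takes $\poly(q)D\kappa$ time per batch.

\emph{The perfect matching.} Call a member \emph{present} if it is not absent, and let $N$ be the number of present members on each side. Absent vertices and ghosts lie in $\log^3n+1$ colors. By (G2), each vertex has at most $\zeta z'$ edges to them in the final subgraph for its own side. Let $S$ be a set of at most $N/2$ present members on one side. Applying (G3) with $T$ the set of its present neighbors shows that $|T|\ge(1+\psi/2)|S|$.

Keep a bijection $\pi$ from the present members of $A$ to those of $B$. Call a pair $(a,\pi(a))$ \emph{false} if it is not an edge of $H$. Form a digraph with an arc $a\to a'$ whenever $a\ne a'$ and $a$ is adjacent to $\pi(a')$ in $H$. For \emph{every} bijection $\pi$, a set $S$ of at most $N/2$ vertices has at least $\psi|S|/2$ outgoing and $\psi|S|/2$ incoming arcs. So Lemma~\ref{lem:paths} applies.

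At the end of a batch, update $H$ and the present set, and complete $\pi$ arbitrarily. Each change creates $O(1)$ false pairs. For a false pair $(a,\pi(a))$, take an out-neighbor of $a$ and query a path from it back to $a$. Shorten the result to a simple cycle through $a$, and rotate $\pi$ along the cycle. All pairs on the cycle become edges of $H$, so the number of false pairs drops. Each rotation causes $\poly(q)$ operations of Lemma~\ref{lem:paths}. This proves (B3) with $\Gamma=\poly(q)$.

Creating the block takes $\poly(q)D|X|$ time in the same way. It has $\Omt(D|X|)$ distinct edges, so the total for all blocks is $\poly(q)|E(G)|$.
\end{proof}

\appendix

\section{Proof of the Balancing Lemma}\label{app:balance}

We prove Lemma~\ref{lem:balance}. When a supply increases, or an arc of $F$ is deleted, we \emph{withhold} the unit of load that this would add to a node. Let $\ell(v)$ be the load of $v$ minus its withheld units, and let $\ell^+=\max(\ell,0)$. Updates never increase $\ell$.

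Let $\tau=\lfloor\eta\lambda/(100\log n)\rfloor\ge1$. Each node has an integer \emph{level}, initially $0$, with $|\ell^+(v)-\tau\cdot\mathrm{level}(v)|<\tau$. When this is about to fail, we reset the level to $\ell^+(v)/\tau$ and queue the arcs at $v$ for inspection. This costs $O(\Delta)$ once per $\tau$ changes to $\ell(v)$. New arcs are queued as well. There are two moves:
\begin{itemize}[itemsep=0pt]
\item add an arc outside $F$ that descends by at least $8$ levels;
\item remove an arc of $F$ that does not descend.
\end{itemize}
\Settle\ makes moves while it can. If some $\ell(v)$ then exceeds $\lambda$, it reports an obstruction. Otherwise it releases one withheld unit and repeats. It succeeds when no withheld unit is left.

\emph{Number of moves.} Let $\Psi=\frac12\sum_v\ell^+(v)^2+4\tau|F|$, which starts at $0$. Shifting a unit of load from $v$ to $w$ changes the first term by at most $\ell^+(w)-\ell^+(v)+1$. So adding an arc changes $\Psi$ by at most $-6\tau+1+4\tau\le-\tau$. Removing an arc changes it by at most $2\tau+1-4\tau\le-\tau$. Updates do not raise $\Psi$, and a release raises it by at most $\lambda+1$. Hence there are $O(\lambda/\tau)=O(\eta^{-1}\log n)$ moves per withheld unit.

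\emph{Success.} All levels are $O(\lambda/\tau)$, and every arc of $F$ descends. So walks in $F$ are short, and their tails have positive level and thus positive load.

\emph{Obstruction.} Let $U_i$ be the set of nodes of level at least $i$. Starting at the top level, which exceeds $\lambda/\tau-1$, go down in steps of $7$ until $|U_{i-7}|\le(1+\eta)|U_i|$. This takes at most $2\eta^{-1}\log n+1$ steps. Put $U=U_i$ and $U'=U_{i-7}$. Every node of $U'$ has $\ell\ge\lambda-2\tau-21\tau\eta^{-1}\log n\ge\lambda/2$. No arc of $F$ enters $U'$, and every arc from $U$ to $\overline{U'}$ belongs to $F$. Summing the loads over $U'$ gives~\eqref{eq:obs}. We keep the nodes of positive level sorted by level, so these sets are found in $\Ot(|U'|+1/\eta)$ time. \qed

\end{document}
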